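# Firey's conjecture for every even anisotropy in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex body in $\mathbb R^3$ whose cone-volume measure is even is origin-symmetric. The same holds for the $L_p$ surface area measure when $0<p<1$. Thus the logarithmic Minkowski problem with positive even density has exactly one solution among all convex bodies containing the origin. Consequently, for every smooth positive even anisotropy and every power $\alpha\ge1$, the anisotropic Gauss curvature flow takes every smooth strictly convex surface to the same limit shape. The proof rests on a new sharp affine inequality in $\mathbb R^3$ and a dimension-free stability estimate for the logarithmic Minkowski inequality.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$, let $h_K$, $S_K$ and $|K|$ be its support function, surface area measure and volume. We call $K$ *centered* if its centroid is the origin. We write
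$$\mu_K=h_KS_K/|K|$$
for the cone-volume measure, normalized to have mass $n$.

Let $f>0$ be a smooth function on the sphere. The anisotropic Gauss curvature flow is
$$\partial_tX=-\big(f(\nu)\kappa\big)^\alpha\nu, \tag{1}$$
where $\nu$ is the outer normal and $\kappa$ is the Gauss curvature. Up to dilation, its shrinking solitons are the solutions of the $L_p$ Minkowski problem
$$h_K^{1-p}\,dS_K=f\,du,\qquad p=1-1/\alpha. \tag{2}$$
The case $\alpha=1$, $p=0$ is the logarithmic Minkowski problem.

### Previous results

- **Constant $f$.** Firey [F] conjectured that the limit shape is a sphere. Andrews [A1] proved this in $\mathbb R^3$. Higher dimensions and other powers were settled in [GN, AGN, BCD]; see also [IM].
- **Nearly constant $f$.** Uniqueness in (2) was proved by Chen–Feng–Liu [CFL] for $n=3$, $p=0$, and by Böröczky–Saroglou [BS] for all $n$ and $0\le p<1$.
- **Curves.** For $n=2$, $\alpha=1$ and every even $f$, uniqueness and convergence are due to Gage and Gage–Li [G, GL].
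- **Capillary solitons.** Mei–Wang–Weng [MWW] proved that capillary Gauss solitons with acute contact angle are spherical caps. After reflection, this is uniqueness in (2) for one explicit family of even densities. They point out that the general anisotropic problem is wide open.
- **Symmetric or centered solutions.** The logarithmic Brunn–Minkowski conjecture of [BLYZ] was recently proved in [O]. Liu–Sun–Xiong [LSX] extended it to centered bodies and found the equality cases. This gives uniqueness in (2) among *centered* bodies.

The last result does not classify solitons. The origin in (2) is the point to which the soliton shrinks, and it need not be the centroid. In fact uniqueness fails for general $f$ [Y, CLZ, NS]. For general even $f$ and $n\ge3$, convergence of (1) with $\alpha\geq 1$ was known under a symmetry assumption on the initial body. Without that assumption, only subsequential convergence to a weak soliton was known [BG].

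### New results

We settle both questions in $\mathbb R^3$.

**Theorem 1.** *Let $0\le p<1$, and let $K\subset\mathbb R^3$ be a convex body containing the origin, possibly on its boundary. If $h_K^{1-p}S_K$ is even, then $K=-K$.*

*No other convex body containing the origin has the same measure, unless $p=0$ and $K$ is a cylinder. In that case the other solutions arise by dilating direct summands of $K$.*

**Theorem 2.** *Let $f\in C^\infty(S^2)$ be positive and even, and let $\alpha\ge1$. Then (2) has exactly one solution $L$. It is smooth, strictly convex and origin-symmetric. For every smooth initial body $K_0\subset\mathbb R^3$ with positive curvature, the flow (1) shrinks to a point $x_0$ at a finite time $T$, and*
$$\big((2\alpha+1)(T-t)\big)^{-\frac1{2\alpha+1}}(K_t-x_0)\longrightarrow L\quad\text{in }C^\infty .$$

The range of exponents is optimal. For $p<0$, uniqueness can fail even among symmetric solutions with smooth even data [LLL].

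**Corollary 3.** *Let $0<\theta<\pi/2$ and $0\le p<1$. Let $f>0$ be continuous on $\{u\in S^2:u_3\ge\cos\theta\}$, with $f(-u_1,-u_2,u_3)=f(u)$. Then at most one smooth strictly convex capillary surface in $\{x_3\ge0\}$ with contact angle $\theta$ satisfies $h>0$ and $h^{1-p}=f\kappa$.*

The case $p=0$, $f=1-u_3\cos\theta$ is the theorem of [MWW] for surfaces.

Theorem 1 follows from a translation-invariant inequality. Let $w_K(u)=h_K(u)+h_K(-u)$ be the width. For measures $F\,d\sigma$ and $F'\,d\sigma$, define their *parallel sum*, denoted by a colon, to be $\frac{FF'}{F+F'}\,d\sigma$.

**Theorem 4.** *Every convex body $K\subset\mathbb R^3$ satisfies*
$$\int_{S^2}w_K\;d(S_K:S_{-K})\le3|K|,$$
*with equality if and only if $K$ has a center of symmetry.*

The main tool holds in all dimensions.

**Theorem 5.** *Let $K,L\subset\mathbb R^n$ be centered convex bodies, and let $g=\log(h_L/h_K)$. Then*
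$$\inf_{\Lambda}\int\min\{\operatorname{dist}(g,\Lambda),1\}^2\,d(\mu_K+\mu_L)\le135\int g\,d(\mu_K-\mu_L).$$

Here and throughout, $\Lambda$ ranges over the nonempty subsets of $\mathbb R$ with at most $n$ points. The integral on the right is the sum of the deficits in the logarithmic Minkowski inequality for $(K,L)$ and for $(L,K)$. Parallel boxes show that $n$ points are needed.

**Outline.** Center $K$ and put $y=\frac12\log(h_{-K}/h_K)$. The logarithmic Minkowski inequality says that $\int y\,d\mu_K\ge0$. Theorem 4 requires, roughly, the same statement for $\tanh y$. By Theorem 5, the odd function $y$ nearly takes only three values, which must then be $0$ and $\pm b$. On these values $\tanh$ is linear. The constants are good enough to absorb the error for every body.

This step uses $n\le3$. We do not prove Theorems 1, 2 and 4 in higher dimensions.

Section 2 builds on the moment-coordinate method of [O] and [LSX]. The quadratic case of Lemma 6 is their tensor identity. We extend it to arbitrary functions of the tensor and combine it with a Poincaré inequality for eigenvalues. Applying such an inequality to eigenvalues is an idea of Klartag–Kolesnikov [KK]. Standard facts about convex bodies are in [S].

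## 2. An estimate in moment coordinates

### 2.1. Background

Let $V\in C^\infty(\mathbb R^n)$ have bounded Hessian with $D^2V\ge\varepsilon I$, where $\varepsilon>0$. Let $\mathbb E$ denote expectation for the probability measure proportional to $e^{-V}dx$, and assume $\mathbb Ex=0$. For a vector field $X$ put
$$\delta X=X\cdot\nabla V-\operatorname{div}X,$$
so that $\delta$ is the adjoint of $\nabla$. On matrices, $\delta$ acts row by row.

We use the following facts from [LSX, §3.1, in particular Lemmas 3.1 and 3.2].

**(M1)** There is a smooth convex $\varphi$, with $0<D^2\varphi\le(4/\varepsilon)I$, such that $z\mapsto x=\nabla\varphi(z)$ is a diffeomorphism of $\mathbb R^n$ pushing $e^{-\varphi}dz$ to our measure. The field $\tau(x)=D^2\varphi(z)=(D^2\varphi^*(x))^{-1}$ satisfies $\delta\tau=x$.

**(M2)** For $v\in C_c^\infty(\mathbb R^n)$, put $B=\tau(D^2v)\tau$ and $W=\delta B$. Then $W$ is a gradient in the variable $z$.

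**(M3)** As $v$ varies, the functions $\delta W$ form a dense subspace of the orthogonal complement of the affine functions in $L^2$.

The Brascamp–Lieb inequality for $e^{-\varphi}dz$, written in the variable $x$, is
$$\operatorname{Var}F\le\mathbb E\langle\tau\nabla F,\nabla F\rangle. \tag{3}$$
Since $\tau$ is bounded, $\delta\tau=x$ and a cutoff argument give
$$\mathbb E[x\cdot\nabla\psi]=\mathbb E\operatorname{tr}(\tau D^2\psi) \tag{4}$$
for smooth $\psi$ with bounded Hessian.

Finally, $\partial_k\delta X=\delta(\partial_kX)+\sum_jV_{jk}X_j$. Hence, for compactly supported $X'$,
$$\mathbb E[X'\cdot\nabla\delta X]=\mathbb E\Big[D^2V(X,X')+\sum_{j,k}\partial_kX_j\,\partial_jX'_k\Big]. \tag{5}$$

### 2.2. The tensor identity

Fix $v\in C_c^\infty$ and define
$$U=\tau^{1/2}(D^2v)\tau^{1/2},\qquad Y=\tau^{-1/2}(DW)\tau^{1/2},\qquad H=\tau^{1/2}(D^2V)\tau^{1/2}.$$
These matrices are symmetric. For $Y$ this follows from (M2), since $(DW)\tau$ is the Jacobian of $W$ in the variable $z$. Let $r_1\le\dots\le r_n$ be the eigenvalues of $U$. For $\Psi\in C^2(\mathbb R)$ put
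$$I(\Psi)=\mathbb E\operatorname{tr}\big[\Psi(U)+\Psi'(U)(Y-U)-H\Psi(U)\big].$$

**Lemma 6.** *There is a number $\mathsf Q=\mathsf Q(v)\ge0$ such that*

(a) $I(s^2)=2\mathsf Q$;

(b) $|I(\Psi)|\le4\sqrt2\,\|\Psi''\|_\infty\,\mathsf Q$ *whenever $\Psi''$ is bounded;*

(c) $\sum_i\operatorname{Var}r_i\le\mathsf Q$.

*Proof.* By (4), $\mathbb E\operatorname{tr}H=\mathbb E[x\cdot\nabla V]=n$. Also
$$\mathbb E\operatorname{tr}Y=\mathbb E\operatorname{div}W=\mathbb E[W\cdot\nabla V]=\mathbb E\operatorname{tr}(HU).$$
So $I$ vanishes on affine functions. The eigenvalues of $U$ stay in a compact interval. By $C^2$ approximation on that interval, it suffices to treat polynomials $\Psi$ with $\Psi(0)=\Psi'(0)=0$, taking the supremum in (b) over the interval.

Put $f_1=\Psi'$, $f_0=\Psi-s\Psi'$, and $M=(D^2v)\tau=\tau^{-1/2}U\tau^{1/2}$. Both $f_0(M)$ and $f_1(M)$ have compact support. Apply (5) to the $i$-th rows of $B$ and $f_1(M)$, and to the $i$-th rows of $\tau$ and $f_0(M)$. Sum over $i$ and add the two identities. Since $\delta B=W$ and $\delta\tau=x$, we obtain $I(\Psi)=\mathbb EQ_\Psi$, where
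$$Q_\Psi=\sum_{i,j,k}\big(\partial_kB_{ij}\,\partial_jf_1(M)_{ik}+\partial_k\tau_{ij}\,\partial_jf_0(M)_{ik}\big).$$

This is a full contraction of tensors, so it is invariant under linear changes of $x$. The eigenvalues $r_i$ are invariant as well. At a given point we may therefore assume that $\tau=I$ and $D^2v=\operatorname{diag}(r_i)$. Put $c_{ijk}=\varphi^*_{ijk}$ and
$$R_{ijk}=v_{ijk}-r_ic_{ijk},\qquad R'_{ijk}=v_{ijk}-r_jc_{ijk},\qquad R''_{ijk}=v_{ijk}-r_kc_{ijk}.$$
At this point,
$$\partial_k\tau_{ij}=-c_{ijk},\qquad\partial_kB_{ij}=v_{ijk}-(r_i+r_j)c_{ijk},\qquad\partial_jM_{ik}=R_{ijk}.$$
For a polynomial $P$,
$$\partial_jP(M)_{ik}=R_{ijk}\int_0^1P'\big(r_i+\theta(r_k-r_i)\big)\,d\theta.$$
Since $f_1'=\Psi''$ and $f_0'=-s\Psi''$, it follows that
$$Q_\Psi=\sum_{i,j,k}\int_0^1\Psi''\big(r_i+\theta(r_k-r_i)\big)\,R_{ijk}\,\big(R'+\theta(R-R'')\big)_{ijk}\,d\theta. \tag{6}$$

The tensors $R,R',R''$ differ by cyclic permutations of the indices. They therefore have the same norm and the same pairwise inner product, which we call $\rho$. From $|R+R'+R''|^2\ge0$ we get $\rho\ge-\frac12|R|^2$. For $\Psi=s^2/2$, formula (6) gives
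$$Q:=Q_{s^2/2}=\tfrac12(|R|^2+\rho)=\big|\tfrac12(R+R'')\big|^2\ge\tfrac14|R|^2.$$
Setting $\mathsf Q=\mathbb EQ$ proves (a).

Next, $R'$ is orthogonal to $R-R''$, and $|R-R''|^2\le3|R|^2$. Thus
$$\int_0^1|R'+\theta(R-R'')|^2\,d\theta\le2|R|^2.$$
Cauchy–Schwarz in (6) gives
$$|Q_\Psi|\le\sqrt2\,\|\Psi''\|_\infty|R|^2\le4\sqrt2\,\|\Psi''\|_\infty Q,$$
which proves (b).

In the same coordinates, $\partial_jU_{ik}=\frac12(R+R'')_{ijk}$. The functions $r_i$ are Lipschitz and compactly supported. By the Hoffman–Wielandt inequality, almost everywhere
$$\sum_i\langle\tau\nabla r_i,\nabla r_i\rangle\le\sum_j|\partial_jU|^2=Q.$$
Now (3) gives (c). ∎

We need a modified distance to $\Lambda$. Between consecutive points $a<b$ of $\Lambda$, put
$$d_\Lambda(s)=\frac{(s-a)(b-s)}{b-a}=\Big(\frac1{s-a}+\frac1{b-s}\Big)^{-1}.$$
Elsewhere put $d_\Lambda(s)=\operatorname{dist}(s,\Lambda)$. Then $d_\Lambda$ is $1$-Lipschitz, and
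$$\tfrac12\operatorname{dist}(\cdot,\Lambda)\le d_\Lambda\le\operatorname{dist}(\cdot,\Lambda).$$
The function $\Psi=d_\Lambda^2$ is $C^2$, with $|\Psi'|\le2d_\Lambda$ and $-1\le\Psi''\le2$. Indeed, $\Psi''=2-12\theta(1-\theta)$ at $s=a+\theta(b-a)$, and $\Psi''=2$ outside the gaps.

**Lemma 7.** *Put $\Delta=\mathbb E|Y-U|^2+2\mathsf Q$ and $\Lambda=\{\mathbb Er_1,\dots,\mathbb Er_n\}$. Then*
$$\mathbb E|Y|^2=\mathbb E\operatorname{tr}(HU^2)+\Delta,\qquad\mathbb E\operatorname{tr}\big(Hd_\Lambda(U)^2\big)\le5\Delta.$$

*Proof.* The identity is Lemma 6(a). For the inequality, let $\Psi=d_\Lambda^2$ and $\mathsf D=\mathbb E|Y-U|^2$. By Lemma 6(c), $\mathbb E\operatorname{tr}\Psi(U)\le\mathsf Q$. Hence also
$$\mathbb E\operatorname{tr}\big(\Psi'(U)(Y-U)\big)\le2\sqrt{\mathsf Q\mathsf D}.$$
Since $|\Psi''-\frac12|\le\frac32$, parts (a) and (b) give
$$-I(\Psi)=-I(\Psi-s^2/4)-\tfrac12\mathsf Q\le(6\sqrt2-\tfrac12)\mathsf Q\le8\mathsf Q.$$
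Therefore
$$\mathbb E\operatorname{tr}(H\Psi(U))\le9\mathsf Q+2\sqrt{\mathsf Q\mathsf D}\le10\mathsf Q+\mathsf D\le5\Delta.\qquad∎$$

### 2.3. Quantitative concavity for smoothed polytopes

Let $u_1,\dots,u_N$ be unit vectors that positively span $\mathbb R^n$. For $q>0$ and $a\in\mathbb R^N$ put
$$\psi_i(x)=\log\big(1+e^{q(e^{-a_i}x\cdot u_i-1)}\big),$$
$$\mathcal H_q(a)=\min_{\xi\in\mathbb R^n}\log\int\exp\Big(\xi\cdot x-\frac{|x|^2}{2q}-\sum_i\psi_i(x)\Big)dx.$$
The minimization over $\xi$ is the centering device of [LSX]. The minimized function is coercive in $\xi$ and has positive definite Hessian in $\xi$. Hence $\mathcal H_q$ is smooth.

**Proposition 8.** *The numbers $\gamma_i=\partial_i\mathcal H_q(a)$ are positive, and for every $\phi\in\mathbb R^N$,*
$$\inf_\Lambda\sum_i\gamma_i\,d_\Lambda(\phi_i)^2\le-6\,D^2\mathcal H_q(a)(\phi,\phi).$$
*In particular, $\mathcal H_q$ is concave.*

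*Proof.* Take $V=|x|^2/(2q)+\sum_i\psi_i-\xi\cdot x$ with the minimizing $\xi$. Then $\mathbb Ex=0$, so §2.1 applies. Put $H_i=\tau^{1/2}(D^2\psi_i)\tau^{1/2}$. We have $H_i\ge0$ and $\sum_iH_i\le H$.

Replacing $a$ by $a+t\phi$ replaces $\psi_i(x)$ by $\psi_i(e^{-t\phi_i}x)$. Differentiating and using (4), we find
$$\gamma_i=\mathbb E[x\cdot\nabla\psi_i]=\mathbb E\operatorname{tr}H_i>0,$$
$$-D^2\mathcal H_q(\phi,\phi)=\sum_i\phi_i^2\big(\gamma_i+\mathbb ED^2\psi_i(x,x)\big)-\mathbb E(F^\perp)^2.$$
Here $F=\sum_i\phi_i\,x\cdot\nabla\psi_i$, and $F^\perp$ is its component orthogonal to the affine functions. The linear part of $F$ is removed by the minimization in $\xi$.

Fix $\eta>0$. By (M3), choose $v$ with $\mathbb E(F^\perp-\delta W)^2\le\eta$. Then
$$\mathbb E(F^\perp)^2\le2\mathbb E[F\,\delta W]-\mathbb E(\delta W)^2+\eta.$$
Integration by parts gives
$$\mathbb E[F\,\delta W]=\sum_i\phi_i\,\mathbb E\big[\operatorname{tr}(H_iU)+D^2\psi_i(x,W)\big].$$
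By (5) and Lemma 7,
$$\mathbb E(\delta W)^2=\mathbb E\big[D^2V(W,W)+|Y|^2\big]\ge\sum_i\mathbb E\big[D^2\psi_i(W,W)+\operatorname{tr}(H_iU^2)\big]+\Delta.$$
Combine these relations and discard the nonnegative terms $D^2\psi_i(W-\phi_ix,W-\phi_ix)$. This yields
$$-D^2\mathcal H_q(\phi,\phi)+\eta\ge\mathsf P+\Delta,\qquad\mathsf P:=\sum_i\mathbb E\operatorname{tr}\big(H_i(U-\phi_iI)^2\big). \tag{7}$$

Define positive measures $\pi_i$ on $\mathbb R$ by $\int g\,d\pi_i=\mathbb E\operatorname{tr}(H_ig(U))$. The mass of $\pi_i$ is $\gamma_i$. Take $\Lambda$ from Lemma 7, and note that $d_\Lambda(\phi_i)\le|s-\phi_i|+d_\Lambda(s)$. The triangle inequality in $\bigoplus_iL^2(\pi_i)$ gives
$$\sum_i\gamma_id_\Lambda(\phi_i)^2\le\big(\sqrt{\mathsf P}+\sqrt{5\Delta}\big)^2\le6(\mathsf P+\Delta).$$
Use (7) and let $\eta\to0$. ∎

## 3. Stability of the logarithmic Minkowski inequality

For centered convex bodies $K,L\subset\mathbb R^n$, put
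$$y=\tfrac12\log\frac{h_L}{h_K},\qquad m=\tfrac12(\mu_K+\mu_L),\qquad\mathcal E=\tfrac12\int y\,d(\mu_K-\mu_L).$$

**Proposition 9.** *We have $\mathcal E\ge0$, and for all $\ell,\ell'>0$,*
$$\inf_\Lambda\big\|\min\{\ell\,d_\Lambda(y),\ell'\}\big\|_{L^2(m)}\le\big(\sqrt{14}\,\ell+\sqrt2\,\ell'\big)\sqrt{\mathcal E}. \tag{8}$$

Theorem 5 follows by taking $\ell=4$ and $\ell'=1$. Indeed, $\operatorname{dist}(2y,2\Lambda)\le4d_\Lambda(y)$ and $\frac12(4\sqrt{14}+\sqrt2)^2<135$.

Along the usual logarithmic interpolation from $K$ to $L$, we have no direct control of the weights $\gamma_i$ in Proposition 8. We therefore use a penalized path, on which they stay close to $m$.

*Proof.* **Step 1: reduction to polytopes.** Approximate $K$ and $L$ by centered polytopes. The functions $y$ converge uniformly, and the cone-volume measures converge weakly. The functions $\min\{\ell d_\Lambda,\ell'\}$ are uniformly bounded and uniformly Lipschitz. So both sides of (8) pass to the limit, and we may assume that $K$ and $L$ are polytopes.

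Let $u_1,\dots,u_N$ be the union of their facet normals. We identify functions and measures on this set with vectors. Every $m_i$ is positive.

**Step 2: a convex deficit function.** Put
$$P(a)=\{x:x\cdot u_i\le e^{a_i}\text{ for all }i\},\qquad\mathcal H(a)=\min_\xi\log\int_{P(a)}e^{\xi\cdot x}dx.$$
As $q\to\infty$, the function $e^{-\sum\psi_i}$ tends almost everywhere to the indicator of $P(a)$. It is bounded by $\exp\big(-q(\max_ie^{-a_i}x\cdot u_i-1)_+\big)$. Thus the integrals defining $\mathcal H_q$ converge for each $\xi$. Their logarithms are convex in $\xi$ and have a coercive limit, so $\mathcal H_q\to\mathcal H$ pointwise. By Proposition 8, $\mathcal H$ is concave and the convergence is locally uniform.

Let $a^K_i=\log h_K(u_i)$, and define $a^L$ in the same way. We have $\mathcal H(a)\le\log|P(a)|$, with equality at $a^K$ because $K$ is centered. The gradient of $\log|P(a)|$ at $a^K$ is $\mu_K$. Concavity therefore gives
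$$\mathcal H(a)\le\mathcal H(a^K)+\mu_K\cdot(a-a^K),$$
and likewise for $L$.

Let $\mathcal T$ be the average of these two affine majorants. Its gradient is $m$. The function $\mathcal F=\mathcal T-\mathcal H$ is convex and nonnegative, and
$$\mathcal F(a^K)+\mathcal F(a^L)=2\mathcal E.$$
In particular $\mathcal E\ge0$. Moreover $\mathcal F\le2\mathcal E$ on the segment
$$a(t)=\tfrac12(a^K+a^L)+ty,\qquad|t|\le1.$$

**Step 3: the penalized path.** Put $\mathcal F_q=\mathcal T-\mathcal H_q$ and
$$\Theta(b)=\sum_im_i(e^{b_i}-1-b_i),\qquad\mathcal G_q(t)=\min_{b\in\mathbb R^N}\big\{\Theta(b)+\mathcal F_q(a(t)+b)\big\}.$$
Choose a ball about $0$ on whose boundary $\Theta>2\mathcal E+1$. For large $q$ and all $|t|\le1$, the objective is larger on this boundary than at $0$. Its Hessian is positive definite. So it has a unique minimizer $b(t)$, which lies in the ball and is smooth in $t$.

Uniformly in $t$, as $q\to\infty$,
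$$\Theta(b(t))-o(1)\le\mathcal G_q(t)\le\mathcal F(a(t))+o(1).$$
By the mean value theorem there is $t=t_q\in(-1,1)$ with
$$\mathcal G_q''(t)=\mathcal G_q(1)+\mathcal G_q(-1)-2\mathcal G_q(0)\le2\mathcal E+o(1).$$
Fix this $t$. The minimality of $b=b(t)$ says that
$$\gamma_i:=\partial_i\mathcal H_q(a(t)+b)=m_ie^{b_i}.$$
With $\phi=y+\dot b$, it also gives
$$\mathcal G_q''(t)=\sum_i\gamma_i\dot b_i^2-D^2\mathcal H_q(\phi,\phi).$$
Since $d_\Lambda(y_i)\le|\dot b_i|+d_\Lambda(\phi_i)$, Proposition 8 and Cauchy–Schwarz yield
$$\inf_\Lambda\sum_i\gamma_id_\Lambda(y_i)^2\le7\mathcal G_q''(t)\le14\mathcal E+o(1). \tag{9}$$
The elementary inequality $(e^{s/2}-1)^2\le e^s-1-s$ gives
$$\sum_i(\sqrt{\gamma_i}-\sqrt{m_i})^2\le\Theta(b)\le2\mathcal E+o(1). \tag{10}$$
Finally,
$$\sqrt{m_i}\,\min\{\ell d_\Lambda(y_i),\ell'\}\le\ell\sqrt{\gamma_i}\,d_\Lambda(y_i)+\ell'\,|\sqrt{\gamma_i}-\sqrt{m_i}|.$$
Take Euclidean norms, apply (9) and (10), and let $q\to\infty$. ∎

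## 4. Proof of Theorem 4

For equality cases we use the following result [LSX, Theorems 1.3 and 1.5].

**(U)** Let $K,L\subset\mathbb R^n$ be centered. If $\mu_K=\mu_L$, then $K=K_1\oplus\dots\oplus K_r$ and $L=c_1K_1\oplus\dots\oplus c_rK_r$, where the $K_j$ lie in complementary subspaces and $c_j>0$. If $h_K^{1-p}S_K=h_L^{1-p}S_L$ for some $0<p<1$, then $K=L$.

Theorem 4 is translation invariant, so assume that $K$ is centered. Use the notation of Section 3 with $L=-K$. Then $y$ is odd, and $m$ is even with mass $3$. Minkowski's inclusion $-K\subset3K$ gives
$$|y|\le\beta:=\tfrac12\log3<0.55.$$

**Step 1: the deficit.** Write $\mu_{\pm K}=(1\pm\zeta)m$, where $|\zeta|\le1$. Then $\mathcal E=\int\zeta y\,dm$. Put $t=\tanh y$. We have $|t|\le\frac12$ and $h_{\pm K}=\frac12w_K(1\mp t)$, so
$$\frac{w_K}{|K|}S_{\pm K}=\frac{2(1\pm\zeta)}{1\mp t}\,m,\qquad\frac{w_K}{|K|}(S_K:S_{-K})=\frac{1-\zeta^2}{1+\zeta t}\,m.$$
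Therefore
$$J:=3-\frac1{|K|}\int w_K\,d(S_K:S_{-K})=\int\Big(\zeta t+\zeta^2\,\frac{1-t^2}{1+\zeta t}\Big)dm.$$
Since $\frac{1-t^2}{1+\zeta t}\ge1-|t|\ge\frac12$, we obtain
$$J\ge\int\zeta\tanh y\,dm+\frac12\int\zeta^2\,dm. \tag{11}$$

**Step 2: linearizing $\tanh$.** Fix $\eta>0$ and apply Proposition 9 with $\ell=0.21$ and $\ell'=0.05$. Since $(0.21\sqrt{14}+0.05\sqrt2)^2<\frac34$, there is a set $\Lambda$ of at most three points with
$$\int\min\{0.21\,d_\Lambda(y),\,0.05\}^2\,dm\le\tfrac34\mathcal E+\eta. \tag{12}$$
Replacing $\Lambda$ by $-\Lambda$ does not change this integral. We may therefore assume that **$\Lambda$ has at most one positive point**. Let $b$ be that point if it exists and is at most $\beta$. Otherwise let $b=\beta$.

We claim that
$$d_\Lambda(s)\ge\frac{s\,|s-b|}{\beta}\qquad(0\le s\le\beta). \tag{13}$$
The interval $(0,b)$ contains no point of $\Lambda$, so $d_\Lambda(s)\ge s(b-s)/b$ there. If $b<s\le\beta$, then $b=\max\Lambda$ and $d_\Lambda(s)=s-b$. This proves (13).

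Put
$$k(s)=\frac{\tanh s}{s}=\int_0^1\operatorname{sech}^2(\theta s)\,d\theta.$$
On $[0,\beta]$ we have
$$0.91<\frac1{\log3}\le k\le1,\qquad|k'(s)|\le\int_0^12\theta^2s\,d\theta\le\frac{2\beta}3.$$
Define the odd function
$$G(s)=\tanh s-k(b)s=s\big(k(s)-k(b)\big).$$
On $[0,\beta]$ it satisfies $|G|\le0.09\beta<0.05$. By (13), it also satisfies $|G|\le\frac23\beta^2d_\Lambda\le0.21\,d_\Lambda$ there. Hence (12) gives
$$\int G(y)^2\,dm=2\int_{\{y>0\}}G(y)^2\,dm\le\tfrac32\mathcal E+2\eta. \tag{14}$$

**Step 3: conclusion.** Insert $\tanh y=k(b)y+G(y)$ into (11), and use $\zeta G\ge-\frac9{20}\zeta^2-\frac59G^2$. With (14) and $\mathcal E\ge0$, this gives
$$J\ge0.91\,\mathcal E+\frac1{20}\int\zeta^2\,dm-\frac56\mathcal E-\frac{10}9\eta.$$
Letting $\eta\to0$, we conclude that
$$J\ge\frac1{20}\Big(\mathcal E+\int\zeta^2\,dm\Big)\ge0.$$

If $J=0$, then $\zeta=0$, so $\mu_K=\mu_{-K}$. By (U), $K=\bigoplus K_j$ and $-K=\bigoplus c_jK_j$. Projecting onto the $j$-th summand gives $-K_j=c_jK_j$. Comparing volumes gives $c_j=1$, and so $K=-K$.

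Conversely, if $K=-K$, then $S_K:S_{-K}=\frac12S_K$ and equality holds. ∎

## 5. Symmetry and uniqueness

**Proof of Theorem 1.** We keep the given origin. Put $h_\pm=h_{\pm K}\ge0$ and $\sigma=S_K+S_{-K}$. Let $F_\pm=dS_{\pm K}/d\sigma$, so that $F_++F_-=1$. Since $3|K|=\frac12\int(h_+F_++h_-F_-)\,d\sigma$, we have
$$3|K|-\int w_K\,d(S_K:S_{-K})=\frac12\int(F_+-F_-)(h_+F_+-h_-F_-)\,d\sigma. \tag{15}$$

The hypothesis says that $h_+^{1-p}F_+=h_-^{1-p}F_-$ almost everywhere. Call this common value $c(u)$. Where $h_+h_-=0$, we have $c=0$, so $h_+F_+=h_-F_-=0$ and the integrand in (15) vanishes. Elsewhere the integrand equals
$$c^2\,(h_+^{p-1}-h_-^{p-1})(h_+^p-h_-^p)\le0.$$
So equality holds in Theorem 4, and $K$ is symmetric about some point $z$.

It follows that $F_+=F_-$, and hence $h_+=h_-$ almost everywhere with respect to $S_K$. But $h_+(u)-h_-(u)=2z\cdot u$, and $S_K$ is not concentrated on a great circle. Thus $z=0$.

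Any second solution is likewise symmetric, hence centered. When $p=0$ it has the same volume as $K$, because the total mass of the measure is $3|K|$. The remaining assertions follow from (U), since a nontrivial direct sum in $\mathbb R^3$ is a cylinder. ∎

The surface area measure of a cylinder has atoms. So for absolutely continuous even data there is at most one solution.

**Proof of Corollary 3.** Since $\theta<\pi/2$, the surface is the graph of a nonnegative concave function over its base. Together with its reflection in $\{x_3=0\}$, it bounds a convex body $K$. This body is the intersection of the tangent half-spaces of the two graphs. Since $h>0$, it contains the origin. The edge has zero area, so
$$h_K^{1-p}\,dS_K=f(u_1,u_2,|u_3|)\,\mathbf 1_{\{|u_3|\ge\cos\theta\}}\,du.$$
This measure is even and absolutely continuous. By Theorem 1 it determines $K$. ∎

## 6. Proof of Theorem 2

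By Andrews [A2, Theorem 13], the flow exists on a finite interval $[0,T)$ and shrinks to a point. We take this point as the origin.

Put $s=\frac13\log(|K_0|/|K_t|)$, and let $\Omega_s$ be the dilate of $K_t$ with the volume of the unit ball. The bodies $e^{-s}\Omega_s$ decrease. Let $h,S,\kappa$ refer to $\Omega_s$, and let $\langle\cdot\rangle$ denote the mean with respect to $h\,dS$. Define
$$\varrho=c_s\,f\kappa\,h^{-1/\alpha},\qquad c_s=\frac{3|\Omega_s|}{\int fh^p\,du},$$
so that $\langle\varrho\rangle=1$.

The entropy estimates of Böröczky–Guan [BG, Theorem 2.1 and Lemma 3.2] show that the diameters of the $\Omega_s$ are bounded and that
$$\int_0^\infty\Big(\frac{\langle\varrho^{\alpha+1}\rangle}{\langle\varrho^\alpha\rangle}-1\Big)ds<\infty. \tag{16}$$
By Hölder's inequality, the integrand is at least $\langle\varrho^{\alpha+1}\rangle^{1/(\alpha+1)}-1\ge0$.

**Hausdorff convergence.** Let $s_j\to\infty$ be any sequence along which $\Omega_{s_j}$ converges, and call the limit $\Omega$. It is a convex body containing the origin. By (16) there are $s_j'\ge s_j$, with $s_j'-s_j\to0$, at which the integrand tends to zero. Since $e^{s_j-s_j'}\Omega_{s_j'}\subset\Omega_{s_j}$ and the volume of $\Omega_s$ is constant, also $\Omega_{s_j'}\to\Omega$.

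At the times $s_j'$ we have $\langle\varrho^{\alpha+1}\rangle\to1$ and $\langle\varrho\rangle=1$. Clarkson's inequality then gives $\langle|\varrho-1|^{\alpha+1}\rangle\to0$. As in [BG], the total variation of $h^{1/\alpha}dS-c_sf\,du$ is
$$\int|1-\varrho|\,h^{1/\alpha}dS\le\Big(\int|1-\varrho|^{\alpha+1}h\,dS\Big)^{\frac1{\alpha+1}}\Big(\int h^{1/\alpha^2}dS\Big)^{\frac\alpha{\alpha+1}}\longrightarrow0.$$
The constants $c_{s_j'}$ have a positive finite limit. Thus a dilate $L$ of $\Omega$ solves (2).

By Theorem 1, $L$ is the only solution, and $L=-L$. In particular $h_L>0$. Caffarelli's regularity theory for the Minkowski problem [C] shows that $L$ is smooth with positive curvature. Every subsequential limit is the same, so
$$K_t/\lambda(t)\to L,\qquad\lambda(t)=(|K_t|/|L|)^{1/3}.$$

The flow starting from $\lambda L$ is self-similar and has lifetime $\lambda^{2\alpha+1}/(2\alpha+1)$. Comparing $K_t$ with $(1\pm o(1))\lambda(t)L$ gives
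$$(2\alpha+1)(T-t)=(1+o(1))\,\lambda(t)^{2\alpha+1}.$$
This proves the asserted convergence in the Hausdorff metric.

**Smooth convergence.** The rescaled bodies $\lambda^{-1}K_{T+\lambda^{2\alpha+1}r}$, $r<0$, solve (1). As $\lambda\to0$, they converge locally uniformly in $r$ to the smooth solution
$$\big(-(2\alpha+1)r\big)^{1/(2\alpha+1)}L.$$
Locally their boundaries are graphs of convex functions solving
$$\partial_rg=\Phi(Dg)(\det D^2g)^\alpha,$$
with $\Phi$ smooth and positive. Extend the right side by zero outside the positive semidefinite cone. The equation is then degenerate parabolic. Near the $2$-jets of the limit solution it is smooth and uniformly parabolic.

Wang's small perturbation theorem [W, Theorem 1.1] gives uniform interior $C^{2,\gamma}$ bounds for solutions of such an equation that are sufficiently close in $C^0$ to the smooth solution. Interpolation and Schauder estimates then give convergence in $C^\infty$. ∎

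## References

[A1] B. Andrews, Gauss curvature flow: the fate of the rolling stones, *Invent. Math.* 138 (1999).

[A2] B. Andrews, Motion of hypersurfaces by Gauss curvature, *Pacific J. Math.* 195 (2000).

[AGN] B. Andrews, P. Guan, L. Ni, Flow by powers of the Gauss curvature, *Adv. Math.* 299 (2016).

[BCD] S. Brendle, K. Choi, P. Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, *Acta Math.* 219 (2017).

[BG] K. J. Böröczky, P. Guan, Anisotropic flow, entropy and $L^p$-Minkowski problem, arXiv:2307.12107.

[BLYZ] K. J. Böröczky, E. Lutwak, D. Yang, G. Zhang, The log-Brunn–Minkowski inequality, *Adv. Math.* 231 (2012).

[BS] K. J. Böröczky, C. Saroglou, Uniqueness when the $L_p$ curvature is close to be a constant for $p\in[0,1)$, arXiv:2308.03367.

[C] L. Caffarelli, A localization property of viscosity solutions to the Monge–Ampère equation and their strict convexity; and Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation, *Ann. of Math.* 131 (1990).

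[CFL] S. Chen, Y. Feng, W. Liu, Uniqueness of solutions to the logarithmic Minkowski problem in $\mathbb R^3$, *Adv. Math.* 411 (2022).

[CLZ] S. Chen, Q.-R. Li, G. Zhu, The logarithmic Minkowski problem for non-symmetric measures, *Trans. Amer. Math. Soc.* 371 (2019).

[F] W. J. Firey, Shapes of worn stones, *Mathematika* 21 (1974).

[G] M. Gage, Evolving plane curves by curvature in relative geometries, *Duke Math. J.* 72 (1993).

[GL] M. Gage, Y. Li, Evolving plane curves by curvature in relative geometries II, *Duke Math. J.* 75 (1994).

[GN] P. Guan, L. Ni, Entropy and a convergence theorem for Gauss curvature flow in high dimension, *J. Eur. Math. Soc.* 19 (2017).

[IM] M. N. Ivaki, E. Milman, Uniqueness of solutions to a class of isotropic curvature problems, arXiv:2304.12839.

[KK] B. Klartag, A. Kolesnikov, Eigenvalue distribution of optimal transportation, *Anal. PDE* 8 (2015).

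[LLL] Q.-R. Li, J. Liu, J. Lu, Nonuniqueness of solutions to the $L_p$ dual Minkowski problem, *Int. Math. Res. Not.* (2022).

[LSX] Y. Liu, Q. Sun, G. Xiong, The centered logarithmic Brunn–Minkowski inequality, arXiv:2610.10152.

[MWW] X. Mei, G. Wang, L. Weng, Uniqueness of capillary Gauss solitons, arXiv preprint, August 2026.

[NS] M. Novaga, A. Stancu, High multiplicity for the planar logarithmic Minkowski problem, arXiv:2612.07474.

[O] OpenAI, The logarithmic Brunn–Minkowski conjecture, preprint, September 2026, github.com/openai/math.

[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[W] Y. Wang, Small perturbation solutions for parabolic equations, *Indiana Univ. Math. J.* 62 (2013).

[Y] H. Yagisita, Non-uniqueness of self-similar shrinking curves for an anisotropic curvature flow, *Calc. Var. Partial Differential Equations* 26 (2006).
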